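\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\Ag}{\mathcal A_g}
\newcommand{\Mg}{\mathcal M_g}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\LG}{\operatorname{LG}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\nil}{\mathrm{nil}}

\begin{document}

\title{Finding Smooth Curves with Prescribed $p$-Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In [\textit{SIGMA} \textbf{22} (2026), 001], Mukhin and Varchenko determined the solutions of a family of qKZ equations in characteristic $p$ with the help of two flat subbundles that annihilate each other. We study similar pairs for the Gauss--Manin connection of a family of stable curves, in order to decide which group schemes occur as the $p$-torsion of Jacobians. We prove, for every prime $p$, that each Ekedahl--Oort stratum of codimension at most $g$ in $\Ag$ contains the Jacobian of a smooth curve at which the Torelli map is transversal to the stratum. Consequently all types of $p$-torsion and all symmetric Newton polygons of $p$-rank $g-n$ occur for smooth curves once $g\geq n(n+1)/2$. For $p=2$ the bound in the transversality theorem is sharp.
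\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p$. The $p$-torsion group schemes of principally polarized abelian varieties of dimension $g$ over $k$ are classified by their Ekedahl--Oort types, see \cite{O1,EG}. A type is a strict partition $\mu=(\mu_1>\dots>\mu_a>0)$ with $\mu_1\leq g$. The $p$-rank is $g-\mu_1$, and the $a$-number is the number of parts. The abelian varieties of type $\mu$ form a smooth stratum of codimension $|\mu|=\mu_1+\dots+\mu_a$ in the moduli space $\Ag$. Multiplication by an ordinary abelian variety does not change $\mu$.

It is an open problem to determine which types, and which Newton polygons, occur for Jacobians of smooth curves, see \cite{P1,P2,LMPT}.

In \cite{FG}, Faber and van der Geer showed that all $p$-ranks occur, with the expected codimension in $\Mg$. In \cite{P1}, Pries posed the problem for curves of $p$-rank $g-n$ and studied $n=2,3$. She realized the types $(2)$ and $(3)$ and, for $p\geq5$, the type $(2,1)$. In \cite{P3}, she realized all Newton polygons of $p$-rank at least $g-4$. In \cite{PU}, Pries and Ulmer showed that every $BT_1$ group scheme is a direct factor of the $p$-torsion of some Jacobian, with a complementary factor that is not prescribed.

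This paper solves the problem for every $n$ and every $p$, provided that $g\geq n(n+1)/2$. The main result is more precise.

\begin{thm}\label{in1}
Let $g\geq2$ and let $\mu$ be a strict partition with $|\mu|\leq g$. Then there is a smooth curve of genus $g$ and type $\mu$ over $k$ at which the Torelli map $\Mg\to\Ag$ is transversal to the stratum of type $\mu$. In particular, the curves of type $\mu$ form a locus with a component of dimension $3g-3-|\mu|$.
\end{thm}

See Theorem \ref{main} and Corollary \ref{conormal}.

\begin{thm}\label{in2}
Let $g\geq n(n+1)/2$. Then for every principally polarized abelian variety $A$ of dimension $g$ and $p$-rank at least $g-n$ there is a smooth curve whose Jacobian $J$ satisfies $J[p]\cong A[p]$.
\end{thm}

See Corollary \ref{torsion}.

\begin{thm}\label{in3}
A symmetric Newton polygon of height $2g$ occurs for a smooth curve over $k$ in each of the following cases:
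\begin{enumerate}
\item[(i)] its stratum in $\Ag$ has codimension at most $g/2$;
\item[(ii)] its $p$-rank is at least $g-n$, where $n(n+1)/2\leq g$.
\end{enumerate}
\end{thm}

See Theorem \ref{newton}. Oort conjectured that the sum of two Newton polygons of smooth curves is again the Newton polygon of a smooth curve \cite[Conjecture 8.5.7]{O5}. By (ii), this holds after adding a sufficiently large ordinary summand.

For $p=2$, the bound $|\mu|\leq g$ in Theorem \ref{in1} cannot be replaced by $|\mu|\leq g+1$, see Lemma \ref{two}. We do not determine which strata of codimension greater than $g$ contain smooth curves, and we do not prove Oort's conjecture itself.

The method has a parallel in \cite[Sections 6 and 7]{MV}, which extends \cite{VV}. There the $p$-hypergeometric solutions span a flat subbundle. Its annihilator is the corresponding subbundle of the dual connection, and the remaining information is carried by the quotient. Ranks at a generic point are read off from leading terms. We use pairs of orthogonal flat subbundles twice. One pair gives a subquotient of de Rham cohomology on which the connection has no poles at nodal curves. Other pairs give the equations of the tangent space to a stratum. The leading terms of these equations at a nodal curve can be made independent by joining two curves at sufficiently many points.

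Several ingredients are due to earlier authors. The flatness of the image of Frobenius is in \cite{K}. The comparison of the strata with Schubert cells on a flag bundle is due to Ekedahl and van der Geer \cite{EG}, and Proposition \ref{deform} is a variant of their local description. Lemma \ref{leading} is an algebraic form of the variational formulas of Fay and Yamada \cite{Fay,Y}. Induction on the genus by attaching an elliptic curve is used in \cite{P1,P3}.

On types and Newton polygons realized by abelian covers of the projective line, see \cite{LMPT,LMS,B,S}.

\section{Zips and final flags}

\subsection{Notations}

We write $[a,b]$ for an interval of integers. When $n$ is fixed, we put $j^*=2n+1-j$. Curves are projective and connected.

Let $R$ be a local $k$-algebra. A \emph{zip} of rank $2n$ over $R$ is a free module $H$ of rank $2n$ with the following data:
\begin{itemize}
\item a perfect alternating form $\langle\,,\rangle$;
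\item two Lagrangian direct summands $E$ and $D$;
\item a $p$-linear map $F\colon H\to H$ that vanishes on $E$ and induces an isomorphism $(H/E)^{(p)}\to D$.
\end{itemize}
These are the symplectic $F$-zips of \cite{MW}. For a submodule $N$, we denote by $F(N)$ the span of its image. The first de Rham cohomology of a principally polarized abelian variety or of a smooth curve is a zip, with $E$ the space of regular differentials.

\subsection{Final flags}

Let $H$ be a zip of rank $2n$ over an algebraically closed field. A complete flag $D_\bullet$ in $H$ is \emph{final} if, for every $j$, we have $D_j^\perp=D_{2n-j}$ and $F(D_j)$ is a member of the flag. Then $D_n=D$. We use two results of Oort \cite{O1}, see also \cite{EG,MW}.

\begin{enumerate}
\item[(O1)] The subspaces obtained from $0$ by repeatedly applying $N\mapsto N^\perp$ and $N\mapsto F(N)$ form a flag, called \emph{canonical}. If $N\subset N'$ are consecutive members, then $N'\cap E=N\cap E$ or $N'+E=N+E$.
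\item[(O2)] A final flag exists.
\end{enumerate}

A final flag contains the canonical flag. Denote
\[
V=\{j\in[1,2n]\mid D_j\cap E\neq D_{j-1}\cap E\}.
\]
Exactly one of $j$, $j^*$ lies in $V$. Since $\ker F=E$, we have
\begin{equation}\label{FD}
F(D_j)=D_m,\qquad m=\big|[1,j]\setminus V\big|.
\end{equation}
By (O1), the function $j\mapsto\dim(D_j\cap E)$ is linear between the dimensions of consecutive canonical subspaces. Hence $V$ does not depend on the final flag.

The \emph{type} of $H$ is the strict partition $\mu$ with parts $n+1-j$, where $j\in V\cap[1,n]$. It has $\dim(D\cap E)$ parts. The stable image of $F$ has dimension $n-\mu_1$, where $\mu_1=0$ if $\mu$ is empty.

\subsection{Products of differentials}

For a set $I\subset[0,2n]$ invariant under $j\mapsto 2n-j$, define
\[
\N_I=\sum_{j\in I}(D_j\cap E)\cdot(D_j^\perp\cap E)\subset\Sym^2E,
\qquad \N(H)=\N_{[0,2n]}.
\]
For $j\in V$, choose $\varepsilon_j\in D_j\cap E$ not in $D_{j-1}$. These vectors form a basis of $E$.

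\begin{lem}\label{N}
\begin{enumerate}
\item[(i)] The monomials $\varepsilon_i\varepsilon_j$ with $i,j\in V$, $i\leq j$, $i+j\leq2n$ form a basis of $\N(H)$, and $\dim\N(H)=|\mu|$.
\item[(ii)] The space $\N(H)$ is spanned by the spaces $(N\cap E)\cdot(N^\perp\cap E)$ with $N$ canonical. In particular, it does not depend on the final flag.
\item[(iii)] For an orthogonal sum of zips, we have
\[
\N(H'\oplus H'')=\N(H')\oplus\N(H'')\oplus\N^\times,\qquad \N^\times\subset E'\otimes E''.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We have $\varepsilon_i\in D_m$ and $\varepsilon_j\in D_m^\perp$ if and only if $i\leq m\leq2n-j$. This gives the basis. For $i\in V\cap[1,n]$, the interval $[i,i^*]$ contains $n+1-i$ elements of $V$, and $i^*\notin V$. This gives the dimension.

Let $N\subset D_j\subset N'$, where $N$, $N'$ are consecutive canonical subspaces. If $N'\cap E=N\cap E$, then the summand for $D_j$ lies in the summand for $N$. If $N'+E=N+E$, then $D_j^\perp\cap E=N'^\perp\cap E$, and it lies in the summand for $N'$. This proves (ii).

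The canonical subspaces of $H'\oplus H''$ are the sums $N'\oplus N''$, where $N'$ and $N''$ are obtained from $0$ by the same sequence of operations. Hence (iii) follows from (ii).
\end{proof}

A smooth curve $C$ of positive genus is called \emph{transversal} if the multiplication map
\[
\N\big(H^1_{\rm dR}(C)\big)\to H^0\big(C,\omega_C^{\otimes2}\big)
\]
is injective. Every elliptic curve is transversal.

\subsection{Removing fixed vectors}

\begin{lem}\label{reduce}
Let $H$ be a zip over a local ring. Let $e_1,\dots,e_f$ be vectors fixed by $F$ and linearly independent over the residue field, and let $U$ be their span. Then $\bar H=U^\perp/U$ is a zip with $\bar E=E\cap U^\perp$ and $\bar D=D/U$. At every geometric point, $H$ and $\bar H$ have the same type and $\N(H)=\N(\bar H)$.
\end{lem}

\begin{proof}
We have $U\subset D\subset U^\perp$. In every fiber $U\cap E=0$, because $F$ is injective on $U$. Hence $U^\perp+E=H$, and $\bar E$ is identified with a Lagrangian summand of $\bar H$. The map $F$ induces an isomorphism from the Frobenius twist of $\bar H/\bar E=H/(U+E)$ to $D/U$.

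At a geometric point, take the preimages of the members of a final flag of $\bar H$. Add the spans of $e_1,\dots,e_i$ for $i<f$ and their orthogonal complements. This is a final flag of $H$, since $F$ maps these complements onto $D$. Its set $V\cap[1,\frac12\operatorname{rank}H]$ is that of $\bar H$ shifted by $f$, and the added members contribute nothing to $\N$.
\end{proof}

Over $k$, the stable image of $F$ has a basis of fixed vectors. The corresponding zip $\bar H$ is denoted by $H^{\nil}$. Its rank is $2\mu_1$.

\section{Flat subbundles and orthogonality}

\subsection{Connections}

Let $R$ be a ring of formal power series over $k$ in finitely many variables, and let $\Omega$ be its module of continuous differentials. The subscript $0$ denotes the fiber at the origin.

A \emph{connection on a zip} $H$ over $R$ is a connection $\nabla$ that preserves the form and satisfies $\nabla(Fx)=0$ for all $x\in H$. Then every submodule $F(N)$ is flat, that is, stable under $\nabla$. The orthogonal complement of a flat submodule is also flat.

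Since $E$ is isotropic, the expression $\langle\nabla a,b\rangle$ is $R$-bilinear and symmetric in $a,b\in E$. It defines the Kodaira--Spencer map
\[
\ks\colon\Sym^2E\to\Omega,\qquad ab\mapsto\langle\nabla a,b\rangle .
\]
Let $\LG$ be the Lagrangian Grassmannian of $H_0$. Its cotangent space at $E_0$ is $\Sym^2E_0$.

\begin{lem}\label{frame}
Let $\D$ be a flag of flat direct summands of $H$, closed under orthogonal complements. Then there is a symplectic trivialization $H\cong H_0\otimes R$ in which $\D$ is constant and the matrix of $\nabla$ vanishes at the origin. The map $\Spec R\to\LG$ defined by $E$ in this trivialization has cotangent map $\ks_0$ at the origin.
\end{lem}

\begin{proof}
Choose a symplectic trivialization in which $\D$ is constant. The matrix $A$ of $\nabla$ has values in the Lie algebra of the parabolic subgroup $P$ stabilizing $\D_0$. Since $P$ is smooth, there is $b\in P(R)$ with $b_0=1$ and $db=-A$ at the origin. Change the trivialization by $b$. At the origin, $\nabla$ is now the ordinary derivative, which gives the last statement.
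\end{proof}

\subsection{Markings}

Let $H_0$ be a zip of rank $2n$ over $k$, with set $V$. A \emph{marking} of $H_0$ is a final flag $D_\bullet$ together with a set $I$ of one of two kinds.

\begin{enumerate}
\item[(1)] $I=[0,2n]$. The type of the marking is the type of $H_0$.
\item[(2)] $I=[0,2n]\setminus\{r,2n-r\}$, where $r<n$, $r\in V$, and $r+1\notin V$. The type of the marking is the partition associated with the set $s_r(V)$, where $s_r$ exchanges $r$ with $r+1$ and $r^*$ with $(r+1)^*$.
\end{enumerate}

In the second case, the type of the marking is obtained from that of $H_0$ by decreasing one part by $1$. The basis of $\N_I$ is obtained from the basis in Lemma \ref{N} by deleting the single monomial $\varepsilon_r\varepsilon_{2n-r}$. Thus $\dim\N_I=|\mu|$ for every marking of type $\mu$.

Given a marking of type $\mu$, define
\[
O=\{L\in\LG\mid \dim(D_j\cap L)=\dim(D_j\cap E_0)\ \text{for all } j\in I\}.
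\]

\begin{lem}\label{orbit}
The variety $O$ is smooth of codimension $|\mu|$. Its conormal space at $E_0$ is $\N_I$. For $L\in O$, the spaces $D_j\cap L$, $j\in I$, form a complete flag in $L$.
\end{lem}

\begin{proof}
The set $O$ is an orbit of the parabolic subgroup stabilizing $(D_j)_{j\in I}$, so it is smooth. For a marking of the first kind it is the Schubert cell of $V$. For a marking of the second kind it is the union of the open cell of $s_r(V)$ and the closed cell of $V$. In both cases the codimension is $|\mu|$.

On $O$, the spaces $D_j\cap L$, $j\in I$, form vector bundles. If $a$ is a local section of $D_j\cap L$, then its derivatives lie in $D_j$, and so are orthogonal to every $b\in D_j^\perp\cap L$. Thus $\N_I$ is contained in the conormal space, and the dimensions agree.

The last statement holds because $V$ contains exactly one element of each of the pairs $\{r,r+1\}$ and $\{(r+1)^*,r^*\}$ for a marking of the second kind.
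\end{proof}

\subsection{Deformations of a marking}

\begin{prop}\label{deform}
Let $H$ be a zip with connection over $R$, and let $H_0$ have a marking of type $\mu$. Assume that $\ks_0$ is injective on $\N_I$. Then there is a closed subscheme $Z\subset\Spec R$ with the following properties.
\begin{enumerate}
\item[(i)] $Z$ is formally smooth of codimension $|\mu|$, and its tangent space $T_0Z$ is the annihilator of $\ks_0(\N_I)$.
\item[(ii)] Assume that the marking is of the first kind, or that $\ks_0(\N(H_0))$ does not annihilate $T_0Z$. Then at the geometric generic point $\xi$ of $Z$ the zip $H_\xi$ has type $\mu$, and $\ks\colon\N(H_\xi)\to\Omega\otimes k(\xi)$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the bundle of complete flags in $E$. Let $R'$ be its completed local ring at the flag formed by the spaces $D_j\cap E_0$. It is a power series ring over $R$. Pull the zip and the connection back to $R'$. Extend the tautological flag $E_1\subset\dots\subset E_n=E$ by $E_{2n-i}=E_i^\perp$, and define
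\[
\D_i=F(E_{n+i}),\qquad \D_{2n-i}=\D_i^\perp,\qquad i\in[0,n].
\]
This is a complete flag of flat direct summands. Its value at the origin is $D_\bullet$. Indeed, the spaces $D_j+E_0=(D_j^\perp\cap E_0)^\perp$ run through the spaces $E_{n+i}$ at the origin, and $F(D_j+E_0)=F(D_j)$ is a member of $D_\bullet$.

Apply Lemma \ref{frame} to $\D_\bullet$. The flag $E_\bullet$ then defines a map $\pi\colon\Spec R'\to\Fl$ to the variety of complete symplectic flags in $H_0$. At the origin, $d\pi$ is computed by $\nabla$. Therefore $d\pi$ maps the tangent space of the fiber of $\Spec R'\to\Spec R$ isomorphically onto the tangent space of the fiber of $\Fl\to\LG$. The induced map on the quotients is dual to $\ks_0$.

By Lemma \ref{orbit}, the flags $(D_j\cap L)_{j\in I}$ define a section $\tilde O\subset\Fl$ over $O$. By the hypothesis and the description of $d\pi$, the map $\pi$ is transversal to $\tilde O$. Hence $Z=\pi^{-1}(\tilde O)$ is formally smooth, and its tangent space projects isomorphically onto the annihilator of $\ks_0(\N_I)$. In particular, $Z\to\Spec R$ is a closed immersion. This proves (i).

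At a geometric point of $Z$, every space $\D_j\cap E$ is a member of $E_\bullet$. Hence every space $\D_j+E$ has the form $E_{n+i}$, and then $F(\D_j)=\D_i$. Thus $\D_\bullet$ is a final flag. The type is determined by the Schubert cell that contains $E$.

For a marking of the first kind, this type is $\mu$. For a marking of the second kind, suppose that $\xi$ maps to the closed cell of $O$. Then so does the integral scheme $Z$. The conormal space of that cell at $E_0$ is $\N(H_0)$, so $\ks_0(\N(H_0))$ annihilates $T_0Z$, contrary to the assumption. Hence $H_\xi$ has type $\mu$.

The conormal bundle of $O$ pulls back to a direct summand of $\Sym^2E$ on $Z$, with fibers $\N_I$ at the origin and $\N(H_\xi)$ at $\xi$. The map $\ks$ is injective on the first fiber, hence on the second.
\end{proof}

\begin{cor}\label{conormal}
The conormal space of the Ekedahl--Oort stratum at a point $A\in\Ag$ is $\N(H^1_{\rm dR}(A))$. A smooth curve of genus $g\geq2$ is transversal if and only if the Torelli map is transversal to its stratum at that curve.
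\end{cor}

\begin{proof}
Apply Proposition \ref{deform} to the universal deformation of $A$, where $\ks$ is an isomorphism, with a marking of the first kind. The scheme $Z$ lies in the stratum. The stratum is smooth of the same codimension \cite{O1,EG}, so the two coincide. Finally, the cotangent map of the Torelli map is the multiplication of differentials.
\end{proof}

\section{Splitting of types}

A marking of $H'\oplus H''$ is called \emph{split} if
\[
\N_I=\N(H')\oplus\N(H'')\oplus K,\qquad K\subset\N^\times .
\]
By Lemma \ref{N}, every marking of the first kind is split, with $K=\N^\times$. For a split marking of the second kind, $K$ has codimension $1$ in $\N^\times$. If $\mu'$, $\mu''$ are the types of $H'$, $H''$, and a split marking has type $\mu$, then
\begin{equation}\label{count}
|\mu|=|\mu'|+|\mu''|+\dim K .
\end{equation}

\begin{lem}\label{split}
Let $\mu$ be a strict partition with at least two parts. Then there are nonempty strict partitions $\mu'$, $\mu''$ with the following property. If $H'$, $H''$ are zips over $k$ of types $\mu'$, $\mu''$ and ranks $2\mu'_1$, $2\mu''_1$, then $H'\oplus H''$ has a split marking of type $\mu$.
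\end{lem}

\begin{proof}
Put $n=\mu_1$. Consider any set $W\subset[1,2n]$ that contains $1$ and exactly one element of each pair $\{j,j^*\}$. Let $w$ be the permutation that maps the complement of $W$ increasingly onto $[1,n]$ and maps $W$ increasingly onto $[n+1,2n]$. It commutes with $j\mapsto j^*$. Hence it induces a permutation $\bar w$ of the $n$ pairs, which we label by $[1,n]$.

Suppose that $\bar w$ has more than one cycle. Then $[1,2n]=A\sqcup B$, where $A$ and $B$ are nonempty and invariant under $w$ and $*$. Number the elements of each of $A$, $B$ increasingly. The sets $W\cap A$ and $W\cap B$ then define types $\mu'$ and $\mu''$. We have $w(j)<j$ for $j\notin W$, so the least elements of $A$ and $B$ lie in $W$. Therefore $|A|=2\mu'_1$ and $|B|=2\mu''_1$.

Given zips $H'$, $H''$ of these types and ranks, with final flags $D'_\bullet$, $D''_\bullet$, put
\begin{equation}\label{inter}
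D_j=D'_{|A\cap[1,j]|}\oplus D''_{|B\cap[1,j]|}.
\end{equation}
Then $D_j^\perp=D_{2n-j}$, and the intersections with $E$ jump exactly at $W$. The permutation $w$ maps $[1,j]\setminus W$ onto an interval $[1,m]$ and preserves $A$ and $B$. By \eqref{FD}, this gives $F(D_j)=D_m$. Thus \eqref{inter} is a final flag with set $W$. We choose $\varepsilon_j$ in $E'$ for $j\in A$ and in $E''$ for $j\in B$.

Now let $V\subset[1,2n]$ be the set associated with $\mu$, and let $\bar w$ be its permutation. If $\bar w$ has more than one cycle, the construction with $W=V$ gives a marking of the first kind and of type $\mu$. Assume from now on that $\bar w$ is an $n$-cycle.

\smallskip
\emph{Case 1: there is $r<n$ with $r\notin V$ and $r+1\in V$.} Put $W=s_r(V)$. Then $1\in W$, since $r\neq1$. The permutation of $W$ is $w\circ s_r$. On pairs it is the product of an $n$-cycle and the transposition $(r,r+1)$. So it has two cycles, one containing $r$ and the other $r+1$. The flag \eqref{inter} and the index $r$ form a marking of the second kind and of type $\mu$. Since $2n-r=(r+1)^*$, the deleted monomial $\varepsilon_r\varepsilon_{2n-r}$ lies in $E'\otimes E''$. Hence the marking is split.

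\smallskip
\emph{Case 2: $V\cap[1,n]=[1,a]$ with $a\geq2$.} Then
\[
\bar w(j)=n+1-j\quad\text{for } j\leq a,\qquad \bar w(j)=j-a\quad\text{for } j>a .
\]
The set of $j\in[1,n]$ congruent to $1$ or $n$ modulo $a$ is invariant. It must be all of $[1,n]$, so $a=2$ and $n$ is even.

Take $\mu'=\mu''=(n/2)$. The set of this type is $\{1\}\cup[n/2+1,n-1]$. Every canonical subspace of $H'\oplus H''$ has the form $N'\oplus N''$, with $\dim N'=\dim N''$ and $\dim(N'\cap E')=\dim(N''\cap E'')$. By (O1), the set of $H'\oplus H''$ is obtained from that of $H'$ by replacing each $j$ with $2j-1$, $2j$. The result is $\{1,2\}\cup[n+1,2n-2]=V$. So any marking of the first kind has type $\mu$.
\end{proof}

\begin{exmp}\label{ex}
For $\mu=(3,1)$ we have $V=\{1,3,5\}$, and $\bar w$ is a $3$-cycle. Case 1 applies with $r=2$. The set $W=\{1,2,4\}$ has type $(3,2)$ and splits into $\mu'=(2)$ and $\mu''=(1)$. Here $\dim\N^\times=2$ and $\dim K=1$.
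\end{exmp}

\section{Nodal curves}

\subsection{Logarithmic de Rham cohomology}

Let $C'$, $C''$ be smooth curves of genera $g',g''\geq1$, with zips $H'$, $H''$. Choose distinct points $x_1,\dots,x_m\in C'$ and distinct points $y_1,\dots,y_m\in C''$, where $m\geq1$. Identifying $x_e$ with $y_e$ for each $e$ gives a stable curve $X_0$ of genus
\[
g=g'+g''+m-1 .
\]
Let $X\to\Spec R$ be its universal deformation. Choose coordinates in $R$ so that the $e$-th node persists along $t_e=0$. Denote by $T^\partial$ the space of tangent vectors at the origin annihilated by $dt_1,\dots,dt_m$.

Let $H$ be the first hypercohomology of the complex $\mathcal O_X\to\omega_{X/R}$. We use the following standard facts, see \cite{K,I}, \cite[Chapter III]{FC}, and \cite[Section 5]{EG}.

\begin{enumerate}
\item[(a)] $H$ is a zip of rank $2g$ with $E=H^0(X,\omega_{X/R})$. The Gauss--Manin connection has logarithmic poles along the divisors $t_e=0$, preserves the form, and kills the vectors $Fx$.
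\item[(b)] For $a,b\in E$ and a logarithmic vector field $v$, the function $\langle\nabla_va,b\rangle$ is, up to a universal sign, the Serre duality pairing of $ab$ with the Kodaira--Spencer class of $v$ in $H^1(X,\omega_{X/R}^{-1})$. This identifies quadratic differentials with logarithmic $1$-forms on the base.
\item[(c)] Along $t_e=0$, the $e$-th edge of the dual graph defines a class $\delta_e\in H/t_eH$. It comes from cohomology with coefficients in $\mathbb F_p$, so $F\delta_e=\delta_e$. For $a\in E$, the pairing $\langle a,\delta_e\rangle$ is the residue of $a$ at the node, up to sign. The residue of $\nabla$ is $x\mapsto\pm\langle x,\delta_e\rangle\delta_e$ (the Picard--Lefschetz formula).
\item[(d)] If $\Delta\subset H_0$ is the span of the classes $\delta_e$, then $\Delta^\perp/\Delta=H'\oplus H''$ as zips.
\end{enumerate}

\subsection{A subquotient without poles}

Choose a basis of the stable image of $F$ in $H_0$ consisting of fixed vectors, and lift it to vectors $\tilde e_i\in H$. If $\mathfrak m$ is the maximal ideal of $R$, then $F(\mathfrak m^lH)\subset\mathfrak m^{pl}H$. Hence the sequences $F^l(\tilde e_i)$ converge to vectors $e_i$ fixed by $F$. By (a), these are flat sections. Let $U$ be their span and put $\bar H=U^\perp/U$.

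\begin{lem}\label{regular}
The Gauss--Manin connection induces a connection without poles on the zip $\bar H$. We have $\bar H_0=H'^{\,\nil}\oplus H''^{\,\nil}$.
\end{lem}

\begin{proof}
The submodules $U$ and $U^\perp$ are flat. At the origin, the fixed vector $\delta_e$ is an $\mathbb F_p$-linear combination of the $e_i$. The difference between $\delta_e$ and this combination is a fixed vector in $\mathfrak m(H/t_eH)$, so it is zero. Thus $\delta_e\in U/t_eU$. By (c), the residue of $\nabla$ along $t_e=0$ vanishes on $U^\perp$. The second statement follows from (d).
\end{proof}

Write $\bar E_0=\bar E'\oplus\bar E''$. The elements of $\bar E'$ and $\bar E''$ are regular differentials on $C'$ and $C''$, extended by zero to the other component.

\subsection{Leading terms}

Fix local parameters at the points $x_e$ and $y_e$. They define the values $a(x_e)$, $b(y_e)$ of differentials.

\begin{lem}\label{leading}
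The Kodaira--Spencer map of $\bar H$ has the following properties.
\begin{enumerate}
\item[(i)] If $C'$ and $C''$ are transversal, then $\ks_0$ embeds $\N(H')\oplus\N(H'')$ into $(T^\partial)^*$.
\item[(ii)] There are nonzero constants $c_e$ such that, for $a\in\bar E'$ and $b\in\bar E''$,
\[
\ks_0(ab)=\sum_{e=1}^m c_e\,a(x_e)\,b(y_e)\,dt_e .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $a,b\in\bar E_0$ and $v\in T^\partial$. The product $ab$ is a regular quadratic differential on $C'\sqcup C''$. By (b), the value of $\ks_0(ab)$ on $v$ is its pairing with the deformation of $C'\sqcup C''$ induced by $v$. All first order deformations of $C'\sqcup C''$ arise in this way, which proves (i). It also shows that $\ks_0(ab)$ vanishes on $T^\partial$ if $a\in\bar E'$ and $b\in\bar E''$.

It remains to compute on a subspace complementary to $T^\partial$. Consider the formal family over $k[[t_1,\dots,t_m]]$ that is constant away from the nodes and is given by $uv=t_e$ near the $e$-th node. Here $u$, $v$ are the parameters at $x_e$, $y_e$. Its parameters agree with the former $t_e$ up to units.

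Lift the vector field $t_e\,\partial/\partial t_e$ by the trivialization away from the $e$-th node, and by the derivation $u\mapsto u$, $v\mapsto0$ near that node. The two lifts agree on the punctured branch of $y_e$. On the punctured branch of $x_e$ they differ by the vertical field $u\,\partial/\partial u$. This field therefore represents the Kodaira--Spencer class, up to sign.

Extend $a$, $b$ to sections of $\bar E=E\cap U^\perp$. Near the node write
\[
a=\Big(\alpha_0+\sum_{i\geq1}(\alpha_iu^i+\alpha_{-i}v^i)\Big)\frac{du}{u},\qquad
b=\Big(\beta_0+\sum_{i\geq1}(\beta_iu^i+\beta_{-i}v^i)\Big)\frac{du}{u},
\]
with coefficients in $k[[t_1,\dots,t_m]]$. Substitute $v=t_e/u$ and take the residue at $u=0$. By (b),
\begin{equation}\label{res}
\pm\, t_e\big\langle\nabla_{\partial/\partial t_e}a,b\big\rangle
=\alpha_0\beta_0+\sum_{i\geq1}t_e^i(\alpha_i\beta_{-i}+\alpha_{-i}\beta_i).
\end{equation}
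Both $a$ and $b$ are orthogonal to $\delta_e$ along $t_e=0$. By (c), $\alpha_0$ and $\beta_0$ are divisible by $t_e$. At the origin we have
\[
\alpha_1=a(x_e),\qquad \beta_{-1}=-b(y_e),\qquad \alpha_{-1}=\beta_1=0 .
\]
Dividing \eqref{res} by $t_e$ and evaluating at the origin gives (ii).
\end{proof}

\subsection{Joining two curves}

\begin{prop}\label{glue}
Let $C'$, $C''$ be transversal curves over $k$. Assume that $H'^{\,\nil}\oplus H''^{\,\nil}$ has a split marking of type $\mu$. Then there is a transversal smooth curve over $k$ of type $\mu$ and genus $g'+g''+\dim K$.
\end{prop}

\begin{proof}
Put $m=\dim K+1$, so that $X_0$ has the required genus. Let $\sigma_e$ be the functional $a\otimes b\mapsto a(x_e)b(y_e)$ on $\N^\times$. The space $\N^\times$ consists of sections of a line bundle on the integral surface $C'\times C''$. Hence, for general points $(x_e,y_e)$, the following hold.
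\begin{itemize}
\item Any $m-1$ of the $\sigma_e$ restrict to a basis of $K^*$.
\item If the marking is of the second kind, then $\sigma_1,\dots,\sigma_m$ form a basis of $(\N^\times)^*$.
\end{itemize}
By the first property, there is a relation $\sum_e\tau_e\sigma_e|_K=0$ with all $\tau_e\neq0$.

By Lemma \ref{leading}, the map $\ks_0$ is injective on $K$, and $\ks_0(K)$ vanishes on $T^\partial$. It also embeds $\N(H')\oplus\N(H'')$ into $(T^\partial)^*$. So $\ks_0$ is injective on $\N_I$. Let $Z$ be the subscheme given by Proposition \ref{deform} for the zip $\bar H$.

Choose a tangent vector $v$ with $c_e\,dt_e(v)=\tau_e$ for all $e$. It annihilates $\ks_0(K)$. After adding a vector of $T^\partial$, it also annihilates $\ks_0(\N(H')\oplus\N(H''))$. Then $v\in T_0Z$. Since $dt_e(v)\neq0$, no $t_e$ vanishes identically on the integral scheme $Z$. Therefore the curve $X_\xi$ at the generic point of $Z$ is smooth.

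If the marking is of the second kind, then $v$ does not annihilate $\ks_0(\N^\times)$, because the $\sigma_e$ are independent on $\N^\times$. So part (ii) of Proposition \ref{deform} applies to both kinds of markings. By Lemma \ref{reduce} and (b), the curve $X_\xi$ has type $\mu$ and is transversal.

The canonical flag, its intersections with $E$, and the rank of the multiplication map spread out over a dense open subset of the closure of the image of $\xi$ in $\Mg$. Any $k$-point of this subset gives the required curve.
\end{proof}

\begin{exmp}
Join two supersingular elliptic curves at two points. Here $\dim K=1$, and the curve can be smoothed in a direction with $\tau_1\sigma_1+\tau_2\sigma_2=0$. This gives a curve of genus $3$ and type $(2,1)$ in every characteristic. In Example \ref{ex}, one joins a curve of genus $2$ and type $(2)$ to a supersingular elliptic curve at two points. This gives a curve of genus $4$ and type $(3,1)$.
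\end{exmp}

\section{Curves of a given type}

\subsection{Types with one part}

\begin{lem}\label{onepart}
For every $n\geq1$, there is a transversal smooth curve of genus $n$ and type $(n)$ over $k$.
\end{lem}

\begin{proof}
A curve of genus $n$ has type $(n)$ if and only if its $p$-rank is $0$ and its $a$-number is $1$. Such a curve is transversal, since $\N=\varepsilon_1\cdot E$ and multiplication by a nonzero differential is injective.

We prove existence by induction. For $n=1$, take a supersingular elliptic curve. For $n\geq2$, let $C'$ have genus $n-1$ and type $(n-1)$, and let $C''$ be a supersingular elliptic curve. Let $a$ span $D'\cap E'$ and let $b$ span $E''$. Join the curves at one point, with $a(x_1)\neq0$, and write $t=t_1$. In this case $U=0$ and $\bar H=H$.

Let $Y\subset\Spec R$ be the locus where $\dim(D\cap E)\geq2$. Near $E_0$, the Lagrangians that meet $D_0$ in dimension at least $2$ form a smooth subvariety of $\LG$ of codimension $3$. It is given by the vanishing of a symmetric $2\times2$ matrix, and its conormal space is spanned by $a^2$, $ab$, $b^2$. By Lemma \ref{leading}, the images of these three elements under $\ks_0$ are independent. Apply Lemma \ref{frame} to the flat summand $D$. It follows that $Y$ is irreducible of codimension $3$.

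The locus where $t=0$ and both components are non-ordinary is defined by three equations and is contained in $Y$. Hence it equals $Y$. In particular, $t=0$ on $Y$.

By \cite[Theorem 2.3]{FG}, the locus of $p$-rank $0$ in the moduli space of stable curves of genus $h\geq2$ is pure of codimension $h$. The same holds for elliptic curves, with $h=1$. Thus the locus of $p$-rank $0$ in $\Spec R$ has codimension $n$, while its intersection with $t=0$ has codimension $(n-1)+1+1=n+1$. So it has a point with $t\neq0$. This point is not in $Y$, and gives a smooth curve of type $(n)$. Since the type is constructible on $\mathcal M_n$, there is such a curve over $k$.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{main}
Let $\mu$ be a strict partition and let $g\geq\max(|\mu|,1)$. Then there is a transversal smooth curve of genus $g$ and type $\mu$ over $k$.
\end{thm}

\begin{proof}
First let $g=|\mu|\geq1$, and use induction on $|\mu|$. If $\mu$ has one part, apply Lemma \ref{onepart}. Otherwise, take $\mu'$, $\mu''$ from Lemma \ref{split}. By \eqref{count}, we have $|\mu'|,|\mu''|<|\mu|$. So there are transversal curves $C'$, $C''$ of these types and of genera $|\mu'|$, $|\mu''|$. Their zips $H'^{\,\nil}$, $H''^{\,\nil}$ have ranks $2\mu'_1$, $2\mu''_1$, so the sum has a split marking of type $\mu$. Proposition \ref{glue} gives a transversal curve of type $\mu$ and genus
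\[
|\mu'|+|\mu''|+\dim K=|\mu| .
\]
For empty $\mu$ and $g=1$, take an ordinary elliptic curve.

To pass from genus $g$ to genus $g+1$, apply Proposition \ref{glue} with $C''$ an ordinary elliptic curve and a marking of the first kind. Here $H''^{\,\nil}=0$ and $K=0$.
\end{proof}

\begin{cor}\label{torsion}
If $g\geq n(n+1)/2$, then every type of $p$-rank at least $g-n$ occurs for a smooth curve of genus $g$. If $1\leq a\leq n$ and $g\geq n+a(a-1)/2$, then there is a smooth curve of genus $g$, $p$-rank $g-n$, and $a$-number $a$.
\end{cor}

\begin{proof}
If $\mu_1\leq n$, then $|\mu|\leq n(n+1)/2$. For the second statement, take $\mu=(n,a-1,a-2,\dots,1)$.
\end{proof}

The type and the dimension determine the $p$-torsion group scheme \cite{O1}, so Theorem \ref{in2} follows.

\subsection{Newton polygons}

We regard a symmetric Newton polygon of height $2g$ as a convex function $\nu$ on the real interval from $0$ to $2g$, with $\nu(0)=0$ and $\nu(2g)=g$. We use three results of Oort.

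\begin{itemize}
\item The Newton stratum of $\nu$ has codimension $\sum_{j=1}^g\lceil\nu(j)\rceil$ in $\Ag$, see \cite{O2}.
\item There is a minimal $p$-divisible group $G_\nu$ with polygon $\nu$. Every $p$-divisible group over $k$ whose $p$-torsion is isomorphic to $G_\nu[p]$ is isomorphic to $G_\nu$, see \cite{O3}.
\item The Ekedahl--Oort stratum of $G_\nu[p]$, called the central stream, has codimension $2\sum_{j=1}^g\nu(j)$ in $\Ag$, see \cite{O4}.
\end{itemize}

\begin{thm}\label{newton}
Assume that $2\sum_{j=1}^g\nu(j)\leq g$. Then there is a smooth curve of genus $g$ over $k$ whose Jacobian has $p$-divisible group $G_\nu$, and hence Newton polygon $\nu$. The assumption holds in both cases of Theorem \ref{in3}.
\end{thm}

\begin{proof}
Apply Theorem \ref{main} to the type of $G_\nu[p]$. In case (i) of Theorem \ref{in3}, use $\nu(j)\leq\lceil\nu(j)\rceil$. In case (ii), we have $\nu(j)=0$ for $j\leq g-n$ and $\nu(g-n+i)\leq i/2$ for $i\in[1,n]$. Hence $2\sum_{j=1}^g\nu(j)\leq n(n+1)/2$.
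\end{proof}

\subsection{Characteristic $2$}

\begin{lem}\label{two}
Let $p=2$. If a transversal curve has genus $g$ and $a$-number $a$, then $a(a+1)/2\leq g$. In particular, a transversal curve of genus $g$ and type $\mu=(n,n-1,\dots,1)$ exists if and only if $|\mu|\leq g$.
\end{lem}

\begin{proof}
The space $\N$ contains $\Sym^2(D\cap E)$, and $D\cap E$ is the space of exact regular differentials. Let $z$ be a separating variable. Every rational function has the form $h_0^2+h^2z$, so every exact differential has the form $h^2dz$, compare \cite{SV}. The product of two regular differentials of this form is
\[
h_1^2dz\cdot h_2^2dz=(h_1h_2\,dz)^2 ,
\]
and $h_1h_2\,dz$ is regular because its square is. The squares of regular differentials form a vector space of dimension $g$. Transversality therefore gives $\dim\Sym^2(D\cap E)\leq g$. The last statement follows from this inequality and Theorem \ref{main}.
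\end{proof}

\end{document}
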